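\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Weyl's law for ellipsoids]{Ellipsoidal wave functions and Weyl's law for ellipsoids and confocal shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet and Neumann counting functions of ellipsoids in $\R^d$ and of shells between confocal ellipsoids. For almost every such domain in large dimension, we prove that Weyl's expansion holds to a number of terms proportional to $d$, with no averaging in the spectral parameter. The error is $O(\mu^{(1-c)d})$ for an absolute constant $c>0$. In particular, the remainder in the two-term law is asymptotic to an explicit multiple of $\mu^{d-2}$, given by the total mean curvature. These appear to be the first smooth domains for which a third term of Weyl's law is established.

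The proof rests on explicit deformations of the ellipsoidal wave equation which preserve all quantum numbers and remain regular near separatrices and glancing rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathscr D\subset\R^d$ be a bounded domain with smooth boundary. Let $\mu_1^2\le\mu_2^2\le\cdots$ be its Dirichlet or Neumann eigenvalues, and put $\mathscr N_{\mathscr D}(\mu)=\#\{j:\mu_j\le\mu\}$. Write the expansion of the heat trace as
\begin{equation}\label{heat}
\sum_j e^{-t\mu_j^2}=\sum_{j=0}^{d-1}c_j\,\Gamma\Big(1+\frac{d-j}2\Big)t^{-(d-j)/2}+O(1),\qquad t\to0^+.
\end{equation}
Formally this suggests $\mathscr N_{\mathscr D}(\mu)\approx c_0\mu^d+c_1\mu^{d-1}+c_2\mu^{d-2}+\cdots$. For $d\ge3$ the first three coefficients are (see \cite{BrG})
\[
c_0=\frac{\omega_d|\mathscr D|}{(2\pi)^d},\qquad c_1=\mp\frac{\omega_{d-1}|\partial\mathscr D|}{4(2\pi)^{d-1}},\qquad c_2=\frac{1}{3(4\pi)^{d/2}\Gamma(d/2)}\int_{\partial\mathscr D}H .
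\]
Here $\omega_k$ is the volume of the unit ball of $\R^k$, $H$ is the sum of the principal curvatures, and the upper sign belongs to the Dirichlet problem. The Weyl remainder is
\[
\mathscr R_{\mathscr D}(\mu)=\mathscr N_{\mathscr D}(\mu)-c_0\mu^d-c_1\mu^{d-1}.
\]
Weyl's conjecture $\mathscr R_{\mathscr D}(\mu)=o(\mu^{d-1})$ was proved by Ivrii \cite{Iv} and Melrose \cite{Me} when the periodic billiard trajectories have measure zero; see \cite{SV,Kr} for surveys. The curvature term, studied by Balian and Bloch \cite{BB}, can be seen after smoothing in $\mu$. To see it in $\mathscr N_{\mathscr D}$ itself, one must show that the oscillations of the counting function are $o(\mu^{d-2})$.

Good bounds on these oscillations are known for some domains in which the variables separate. The bound $\mathscr R_{\mathscr D}(\mu)=O(\mu^{2/3})$ holds for disks \cite{KF,CdV2} and ellipses \cite{Ku}. Guo, Jiang, Wang and Yang \cite{GJWY} proved the bound $O(\mu^{d-2+2/3})$ for spherical shells. They lowered $2/3$ to $0.6289\ldots$ for balls and for shells satisfying an arithmetic condition. Their exponent comes from the Gauss circle problem, on which progress continues \cite{CGZZ}. No such progress can reveal the third term, since Eswarathasan, Polterovich and Toth \cite{EPT} showed that the remainder of a ball is at least of order $\mu^{d-3/2}$ on average. As discussed in \cite{GJWY}, this defeats, for balls, the hope of reaching the bound $O(\mu^{d-2})$ familiar from lattice point problems in high dimensions.

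We show that much more than this bound becomes true once the symmetry of the ball is broken. For $0<b<a_1<\dots<a_d$, consider the ellipsoid and the confocal shell
\[
\mathbb E=\Big\{y\in\R^d:\sum_j\frac{y_j^2}{a_j}<1\Big\},\qquad
\mathbb S=\Big\{y\in\mathbb E:\sum_j\frac{y_j^2}{a_j-b}>1\Big\}.
\]
The parameter vector is $\ba=(a_1,\dots,a_d)$ for $\mathbb E$, and $\ba=(a_1,\dots,a_d,b)$ for $\mathbb S$.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $K\ge1$ and $d\ge C_0K$ be integers, and let $\mathscr D$ be $\mathbb E$ or $\mathbb S$. Then for Lebesgue almost every $\ba$, and for either boundary condition,
\[
\mathscr N_{\mathscr D}(\mu)=\sum_{j=0}^{K-1}c_j\mu^{d-j}+O_{\mathscr D}\big(\mu^{d-K}\big)\qquad(\mu\to\infty).
\]
\end{theorem}

Taking $K=3$ determines the true order of the Weyl remainder.

\begin{corollary}
If $d\ge3C_0$, then for almost every ellipsoid $\mathbb E\subset\R^d$ and either boundary condition,
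\[
\mathscr R_{\mathbb E}(\mu)=\frac{\mu^{d-2}}{3(4\pi)^{d/2}\Gamma(d/2)}\int_{\partial\mathbb E}H+O\big(\mu^{d-3}\big).
\]
\end{corollary}

\begin{remark}
These ellipsoids can be taken arbitrarily close to a ball, for which the conclusion is false. Theorem \ref{main} also gives $\mu_{j+1}-\mu_j=O(\mu_j^{1-K})$. The constant $C_0$ is large and we have not optimized it. The theorem says nothing in low dimensions, and it does not identify any particular $\ba$.
\end{remark}

To our knowledge, the bound $\mathscr R_{\mathscr D}(\mu)=O(\mu^{d-2})$ was not known for any smooth bounded domain. The closest results concern flat tori and rectangular boxes, whose eigenvalues are the values of a quadratic form. Theorem \ref{main} is an analogue of Jarn\'ik's metric theorem \cite{Ja} for diagonal forms; see also Bentkus and G\"otze \cite{BG}. For nondegenerate integrable systems on closed manifolds, the lattice point method gives the remainder $O(\mu^{d-2+2/(d+1)})$ \cite{CdV1}.

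The proof goes as follows. We bound a spectral exponential sum in mean square over $\ba$, and apply the Borel--Cantelli lemma and a Tauberian argument. The mean square is a sum, over pairs of eigenvalues, of oscillatory integrals in $\ba$. We show that all these integrals are negligible, except for a proportion $\mu^{-cd}$ of the pairs.

The main difficulty is that an eigenvalue is not a slowly varying function of $\ba$. Its derivatives change abruptly when the corresponding invariant torus crosses a separatrix. Separatrices have codimension one, so the eigenvalues near them are far too numerous to discard. However, each eigenfunction solves $d$ ordinary differential equations, and for all but very few eigenfunctions most of these equations are nondegenerate. To each nondegenerate equation we attach an explicit direction in parameter space. In that direction \emph{all} $d$ equations change only by a change of variable, up to a negligible error (Proposition \ref{deform}). We integrate by parts only in such directions, and never need asymptotics for the degenerate equations. Section \ref{sec4} shows that most pairs of eigenvalues have a suitable direction in common.

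The classical limits of these deformations are of the period-preserving type known from Whitham theory and finite-gap integration \cite{FFM,GS}. The formal solution used to construct them is the Gelfand--Dikii series \cite{GD}.

\medskip
\emph{Notations.} We assume $d\ge10^5$ and fix a compact set $\mathcal A$ of parameter vectors. The number $h>0$ tends to zero. Constants implied by $O$, $\lesssim$ and $\asymp$ may depend on $d$, $\mathcal A$, and fixed auxiliary integers and cutoff functions. The letter $C$ denotes \emph{absolute} constants, whereas $C_d$ may depend on $d$. We put
\[
\varepsilon=h^{1/10},\qquad \rho=h^\delta,\qquad r=\lfloor d/100\rfloor,\qquad s=\lfloor d/10^4\rfloor .
\]
Here $\delta>0$ is an absolute constant, so small that $\rho^{-C}\le\varepsilon^{-1/10^4}$ for each of the finitely many constants $C$ below. A quantity is \emph{tame} if it is $O(\rho^{-C})$. Polynomials are normed by their coefficients.

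\section{Ellipsoidal wave functions}\label{sec2}

We first describe the separated eigenfunctions, and then study how they move with $\ba$. The two types of domain are treated together.

\subsection{Separation of variables}

Put $a_0=0$ and
\[
A(x)=\prod_{j=1}^d(x-a_j),\qquad L=A\partial_x^2+\tfrac12A'\partial_x .
\]
For $\mathbb E$ let $I_0=(0,a_1)$ and $\mathsf B=\{0\}$. For $\mathbb S$ let $I_0=(0,b)$ and $\mathsf B=\{0,b\}$. For $1\le i\le d-1$ let $I_i=(a_i,a_{i+1})$. The ellipsoidal coordinates $x_0<\dots<x_{d-1}$ of a point $y$ are the roots of $\sum_jy_j^2/(a_j-x)=1$. They identify each open orthant of $\mathscr D$ with $I_0\times\dots\times I_{d-1}$, and
\[
\Delta=-4\sum_{i}\frac{L_i}{\prod_{l\ne i}(x_i-x_l)},
\]
where $L_i$ is $L$ acting in $x_i$.

On $I_i$ we use the variable $\sigma$ with $d\sigma=|A|^{-1/2}dx$. It runs over a bounded interval, and $L=\varsigma_i\partial_\sigma^2$, where $\varsigma_i$ is the sign of $A$ on $I_i$. For a real polynomial $V$ of degree at most $d-1$, consider the regular Sturm--Liouville operators
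\begin{equation}\label{SL}
-h^2\partial_\sigma^2-\varsigma_iV\quad\text{on } L^2(I_i,d\sigma),\qquad 0\le i\le d-1.
\end{equation}
At the points of $\mathsf B$ we impose the boundary condition of $\mathscr D$. At $a_j$ we impose the Neumann or the Dirichlet condition in $\sigma$, according as we seek functions even or odd in $y_j$.

A \emph{label} $\iota$ consists of these $d$ parities and of integers $n_0,\dots,n_{d-1}\ge0$. Let $e_i(\ba,V)$ be the $(n_i+1)$-th eigenvalue of \eqref{SL}, and $f_i$ a real normalized eigenfunction. This eigenvalue is simple and depends smoothly on $(\ba,V)$. Put
\[
\Sigma_\iota=\{(\ba,V):e_0=\dots=e_{d-1}=0\}.
\]
Let $-E/4$ be the coefficient of $x^{d-1}$ in $V$. If $(\ba,V)\in\Sigma_\iota$, then $\prod_if_i(x_i)$, extended with the chosen parities, is an eigenfunction of $\mathscr D$ with eigenvalue $\mu^2=E/h^2$.

It is classical that these products form an orthogonal basis; see \cite{Vo} for the general theory. We recall the reason. The St\"ackel operators $K_0,\dots,K_{d-1}$, defined by $L_i+\sum_mx_i^mK_m=0$ for all $i$, commute and are formally symmetric. They have polynomial coefficients in $y$, and $K_{d-1}=\Delta/4$. On an eigenspace of $\Delta$, the equations with $i\ge1$ express the other $K_m$ in terms of the variables $x_1,\dots,x_{d-1}$ alone. So the $K_m$ preserve the boundary condition and the eigenspace. Their joint eigenfunctions with given parities are the products above.

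We call $(\ba,V)\in\Sigma_\iota$ a \emph{spectral point} if $\ba\in\mathcal A$ and $1/20\le E\le20$. Spectral points are always counted with their labels.

\subsection{Properties of spectral points}

\begin{lemma}\label{roots}
At a spectral point,
\[
V(x)=-\frac E4\prod_{m=1}^{d-1}(x-\gamma_m),
\]
and there are points $t_i\in I_i$ with $t_{m-1}<\gamma_m<t_m$. In particular $a_{m-1}<\gamma_m<a_{m+1}$. Moreover $n_i\lesssim h^{-1}$ and $\sup f_i^2\lesssim h^{-1}$.
\end{lemma}

\begin{proof}
We have $\int\varsigma_iVf_i^2\,d\sigma=h^2\int(\partial_\sigma f_i)^2d\sigma\ge0$. Hence $\varsigma_iV(t_i)>0$ for some $t_i\in I_i$. The signs $\varsigma_i$ alternate, which locates all the roots. In particular $V=O(1)$. This gives $n_i\lesssim h^{-1}$ and $\|\partial_\sigma f_i\|_2\lesssim h^{-1}$, and the last bound follows.
\end{proof}

Put $q=V/A$ and $\gamma_d=+\infty$. For $1\le i\le d-1$ the \emph{band}
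\[
B_i=[\max(a_i,\gamma_i),\min(a_{i+1},\gamma_{i+1})]
\]
is the closure of the part of $I_i$ where $q>0$. We call $B_i$ \emph{good} if
\[
|B_i|\ge\rho,\qquad|\gamma_i-a_i|\ge\rho,\qquad|\gamma_{i+1}-a_{i+1}|\ge\rho .
\]
The endpoints of a good band are simple zeros of $AV$, and all other zeros of $AV$ are at distance at least $\rho$ from it. Also $q<0$ on an open interval of length $\rho$ on either side of it. By Lemma \ref{roots}, at most three of the $\gamma_m$ and one of the $a_j$ can be close to any given point. This is why the powers of $\rho$ below do not depend on $d$.

Dots will denote variations. For a vector $\dot\ba$ and a function $X$ define
\begin{align*}
\Lambda=\Lambda[X,\dot\ba]&=\frac12\sum_{j=1}^d\frac{X(x)-\dot a_j}{x-a_j}-X'(x),\\
\mathcal F[X,\dot\ba]&=XV'-2\Lambda V-\frac{h^2}2L\Lambda .
\end{align*}

\begin{lemma}\label{variation}
Let $(\ba,V)\in\Sigma_\iota$, and let $(\dot\ba,\dot V)$ be a real vector. Let $X$ be a smooth function on $\overline{I_l}$ whose value at each endpoint is the velocity of that endpoint. In particular $X(0)=0$ if $l=0$. Then
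\begin{equation}\label{HF}
\dot e_l=-\varsigma_l\int_{I_l}\big(\dot V+\mathcal F[X,\dot\ba]\big)f_l^2\,d\sigma-\frac{h^2}2\Big[|A|^{1/2}\Lambda'f_l^2\Big]_{\partial I_l}.
\end{equation}
\end{lemma}

\begin{proof}
The map $x\mapsto x+tX(x)$ carries $I_l$ to the interval belonging to $\ba+t\dot\ba$. It multiplies $d\sigma$ by $1-t\Lambda+O(t^2)$. Transport $f=f_l$ by this map. Since $e_l=0$, the number $\dot e_l$ is the derivative of the quadratic form of \eqref{SL} on the transported function:
\[
\dot e_l=\int\Big(h^2\Lambda f_\sigma^2+\varsigma_l\Lambda Vf^2-\varsigma_l(\dot V+XV')f^2\Big)d\sigma .
\]
Using $h^2f_{\sigma\sigma}=-\varsigma_lVf$ and integrating by parts twice, we get
\[
h^2\int\Lambda f_\sigma^2\,d\sigma=\int\Big(\varsigma_l\Lambda V+\frac{h^2}2\Lambda_{\sigma\sigma}\Big)f^2d\sigma-\frac{h^2}2\big[\Lambda_\sigma f^2\big].
\]
Finally $\Lambda_\sigma=|A|^{1/2}\Lambda'$ and $\Lambda_{\sigma\sigma}=\varsigma_lL\Lambda$.
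\end{proof}

The boundary term in \eqref{HF} involves only the points of $\mathsf B$, because $A(a_j)=0$.

\begin{lemma}\label{branch}
The set $\Sigma_\iota$ is closed, and it is the graph of a smooth function $\ba\mapsto V$ on an open set of parameters. At a spectral point, the map $e=(e_0,\dots,e_{d-1})$ satisfies
\[
\|\partial_\ba e\|\lesssim1,\qquad\|(\partial_Ve)^{-1}\|\lesssim h^{-2d}.
\]
\end{lemma}

\begin{proof}
Suppose that $V$ and $\widetilde V$ have the same $\ba$ and the same label. By the strict monotonicity of eigenvalues, $V-\widetilde V$ has a zero in each of the $d$ intervals $I_i$. So $V=\widetilde V$.

By \eqref{HF} with $X=0$, the determinant of $\partial_Ve$ in the monomial basis is
\[
\pm\int\prod_{i<l}(x_l-x_i)\prod_if_i(x_i)^2d\sigma_i\ne0 .
\]
The implicit function theorem now gives the first assertion. At a spectral point $f_i^2\lesssim h^{-1}$. So half of the mass of $f_i^2d\sigma$ lies at $\sigma$-distance $\gtrsim h$, and hence at $x$-distance $\gtrsim h^2$, from the ends of $I_i$. The determinant is therefore $\gtrsim h^{2d}$ in absolute value. The bound for $\partial_\ba e$ follows from \eqref{HF} with $X$ affine.
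\end{proof}

\subsection{The deformation attached to a good band}

Let $\Pi(t)=\prod_{p\in\mathsf B}(t-p)^3$. For a polynomial $P$ and a good band $B_i$ define the \emph{period}
\[
\Theta_i(P,V)=\int_{B_i}\frac{P(t)\,dt}{\Pi(t)\sqrt{A(t)V(t)}} .
\]
Let $\beta=(\beta_\alpha)$ be a real vector indexed by the coordinates $\alpha$ of $\ba$, and let $\kappa\in\R^{\mathsf B}$. Define the polynomial $P_{\beta,\kappa}$ by
\begin{equation}\label{Pdef}
\frac{P_{\beta,\kappa}(t)}{\Pi(t)A(t)}=\sum_\alpha\beta_\alpha\Big(\frac1{t-\alpha}-\frac1t\Big)+\sum_{p\in\mathsf B}\kappa_p\Big(\frac{A'(t)}{2A(t)(t-p)^2}-\frac2{(t-p)^3}\Big).
\end{equation}
Its degree is at most $d+4$. The triple poles determine $\kappa$, and the residues then determine $\beta$. Hence
\begin{equation}\label{Pnorm}
\|P_{\beta,\kappa}\|\asymp|(\beta,\kappa)| .
\end{equation}

\begin{proposition}\label{deform}
Fix $M\in\mathbb N$. Let $z_*=(\ba_*,V_*)$ be a spectral point. To each good band $B_i$ of $z_*$ one can attach tame holomorphic functions $\dot\ba^i$, $\dot V^i$ and $k^i=(k^i_p)_{p\in\mathsf B}$ on the complex ball of radius $\rho^4$ about $z_*$. They are real at real points and have the following properties.
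\begin{enumerate}
\item The polynomial $\dot V^i$ has degree at most $d-2$.
\item At any spectral point in the ball, if $\theta_i\in\R$ and $\sum_i\theta_ik^i=0$, then the derivative of $e$ along $\sum_i\theta_i(\dot\ba^i,\dot V^i)$ is $O(h^M|\theta|)$.
\item At $z_*$, for all $\beta$ and $\kappa$,
\[
\beta\cdot\dot\ba^i+\kappa\cdot k^i=\pi^{-1}\Theta_i(P_{\beta,\kappa},V_*)+O\big(h|(\beta,\kappa)|\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a good band $B=B_i$ of $z_*$ and omit the superscript $i$. Let $\mathcal C$ be the positively oriented curve $\dist(x,B)=\rho/2$, and put
\begin{align*}
\mathcal U&=\{x\in\mathbb C:\rho/5<\dist(x,B)<4\rho/5\},\\
\mathcal U'&=\{x\in\mathbb C:2\rho/5<\dist(x,B)<3\rho/5\}.
\end{align*}
On $\mathcal U$ we have $|V|\gtrsim\rho^3$ and $|A|\gtrsim\rho$, for all $(\ba,V)$ in the ball. Neither $0$ nor any coordinate of $\ba$ lies in $\mathcal U$. The curve $\mathcal C$ encloses exactly two zeros of $AV$. So $Y_0=(-q)^{-1/2}$ has a single-valued branch on $\mathcal U$, which is real on $\mathcal U\cap\R$ for real parameters. Collapsing $\mathcal C$ onto the band, we see that for one of the two branches
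\begin{equation}\label{contour}
\frac1{2\pi \mathrm i}\oint_{\mathcal C}\frac{PY_0}{\Pi A}\,dt=\frac1\pi\Theta_i(P,V)
\end{equation}
at $z_*$, and at nearby spectral points. We choose that branch.

We first solve $\mathcal F[Y,0]=0$ approximately. Put $g=A'/(2A)$ and
\[
\mathcal G[Y]=\tfrac12YY''-\tfrac14(Y')^2-\big(\tfrac12g'+\tfrac14g^2\big)Y^2 .
\]
Since $\Lambda[Y,0]=gY-Y'$, a direct computation gives
\[
\mathcal F[Y,0]=\frac AY\big(qY^2+h^2\mathcal G[Y]\big)' .
\]
Define $Y_{m+1}=Y_0(1+h^2\mathcal G[Y_m])^{1/2}$, shrinking the annulus by a small fixed multiple of $\rho$ at each step. Cauchy's estimates give $|Y_{m+1}-Y_m|\lesssim(h^2\rho^{-C})^{m+1}$. After sufficiently many steps we obtain a function $Y$, holomorphic in $x$ and in the parameters, such that
\begin{equation}\label{WKB}
Y=Y_0+O(h^2\rho^{-C}),\qquad\mathcal F[Y,0]=O(h^{M+1})\qquad\text{on a neighborhood of }\overline{\mathcal U'}.
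\end{equation}
We may take this neighborhood to have width $\gtrsim\rho$.

Now set
\[
X(x)=\frac1{2\pi \mathrm i}\oint_{\mathcal C}\Big(\frac1{t-x}-\frac1t\Big)Y(t)\,dt,\qquad x\notin\mathcal C .
\]
This defines holomorphic functions $X_{\rm in}$ inside $\mathcal C$ and $X_{\rm out}$ outside it. Both continue to $\mathcal U'$, where $X_{\rm in}-X_{\rm out}=Y$. Also $X(0)=0$, and $X_{\rm out}$ is bounded at infinity. Define
\[
\dot\alpha=X(\alpha)\quad\text{for each coordinate $\alpha$ of }\ba,\qquad k_p=\Lambda[X,\dot\ba]'(p)\quad\text{for }p\in\mathsf B .
\]
With this choice $\Lambda[X,\dot\ba]$ has no pole at any $a_j$. Hence $\mathcal F[X_{\rm in},\dot\ba]$ and $\mathcal F[X_{\rm out},\dot\ba]$ are holomorphic in their respective domains. The second is $O(|x|^{d-2})$ at infinity, and we let $-\dot V$ be its polynomial part. All these quantities are tame, and (1) holds.

The functions $\dot V+\mathcal F[X_{\rm in},\dot\ba]$ and $\dot V+\mathcal F[X_{\rm out},\dot\ba]$ differ by $\mathcal F[Y,0]$ on $\mathcal U'$, and the second vanishes at infinity. They are therefore given by the Cauchy integral of $\mathcal F[Y,0]$. By \eqref{WKB},
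\begin{equation}\label{small}
\dot V+\mathcal F[X,\dot\ba]=O(h^M)\qquad\text{on }[0,a_d]\setminus\mathcal U' .
\end{equation}

Consider a spectral point in the ball. On $\mathcal U'\cap\R$, replace $X$ by $X_{\rm out}+\zeta Y$, where $\zeta$ is a smooth cutoff at scale $\rho$ passing from $1$ on the inner side to $0$ on the outer side. The resulting function is smooth on $[0,a_d]$, and Lemma \ref{variation} applies to it on every $I_l$.

On $\mathcal U'\cap\R$ the function $\dot V+\mathcal F$ is merely tame, but $f_l$ is negligible there. Indeed, on $\mathcal U\cap I_l$ we have $-\varsigma_lV\gtrsim\rho^3$, so that $(f_l^2)_{\sigma\sigma}\gtrsim h^{-2}\rho^3f_l^2$. Since $f_l^2\lesssim h^{-1}$, the maximum principle shows that $f_l$ is smaller than any power of $h$ on $\mathcal U'\cap I_l$. Together with \eqref{small}, this shows that the integral in \eqref{HF} is $O(h^M)$. The boundary term in \eqref{HF} is a linear function of $k$ whose coefficients do not depend on the band. It cancels in the combination considered in (2), which proves (2).

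Finally, for $X(x)=1/(t-x)-1/t$ and $\dot a_j=X(a_j)$ one finds
\[
\Lambda'(p)=\frac{A'(t)}{2A(t)(t-p)^2}-\frac2{(t-p)^3}.
\]
By linearity and \eqref{Pdef},
\[
\beta\cdot\dot\ba+\kappa\cdot k=\frac1{2\pi \mathrm i}\oint_{\mathcal C}\frac{P_{\beta,\kappa}Y}{\Pi A}\,dt .
\]
Now (3) follows from \eqref{contour} and \eqref{WKB}.
\end{proof}

\begin{remark}
Nothing was assumed about the other bands or about the interval $I_0$. There, several turning points may collide with each other, with some $a_j$, or with the boundary. The proposition also shows that these deformations leave $E$ unchanged, by (1).
\end{remark}

\section{From spectrum counting to volume estimates}\label{sec3}

In this section and the next, $\ba\in\mathcal A$ is fixed and all estimates are uniform in $\ba$. By Lemma \ref{roots}, a spectral point has coordinates $z=(E,\gamma_1,\dots,\gamma_{d-1})$ in the box
\[
\mathcal Z=[1/20,20]\times\prod_{m=1}^{d-1}[a_{m-1},a_{m+1}].
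\]
There are $O(h^{-d})$ spectral points in all. Divide $\mathcal Z$ into cells with sides $\asymp\eta:=h^{1/2}$. For $\mathcal S\subset\mathcal Z$, let $\mathcal S^+$ be the union of the cells that meet $\mathcal S$.

\begin{proposition}\label{count}
The number of spectral points in $\mathcal S$ is $O(h^{-d}|\mathcal S^+|^{1/4})$.
\end{proposition}

\begin{proof}
For $z\in\mathcal Z$ let $V_z=-\frac E4\prod_m(x-\gamma_m)$ and
\[
J_i(z)=\int_{I_i}|AV_z|^{-1/2}dx\gtrsim1 .
\]
Take a cell and any $z$ in it. Every spectral point in the cell has $V=V_z+O(\eta)$ on $[0,a_d]$. Its index $n_i$ is the number of negative eigenvalues of \eqref{SL}. Apply Dirichlet--Neumann bracketing on $\sigma$-intervals of length $\asymp\eta$. It shows that, up to $O(1/\eta)$, the index $n_i$ lies between the two numbers
\[
\frac1{\pi h}\int_{I_i}\big(\varsigma_iV_z\pm O(\eta)\big)_+^{1/2}d\sigma .
\]
These differ by $O(\eta h^{-1}J_i(z))$, and $1/\eta=\eta h^{-1}$. A label determines $V$, by Lemma \ref{branch}. So the cell contains $O(\eta^dh^{-d}\prod_iJ_i(z))$ spectral points. Averaging over $z$ and summing over the cells, we bound the required number by
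\[
O\Big(h^{-d}\int_{\mathcal S^+}\prod_iJ_i(z)\,dz\Big).
\]

By H\"older's inequality it remains to bound $\prod_iJ_i$ in $L^{4/3}(\mathcal Z)$. For $x_i\in I_i$, a point $\gamma$ can be close to at most two of the $x_i$, and these are consecutive. Hence
\[
\int_{a_{m-1}}^{a_{m+1}}\prod_i|x_i-\gamma|^{-2/3}d\gamma\lesssim\prod_{|j-m|\le1}(x_j-x_{j-1})^{-1/3},
\]
where $j$ is restricted to $1\le j\le d-1$. Minkowski's integral inequality gives
\[
\Big\|\prod_iJ_i\Big\|_{4/3}\lesssim\int\prod_i|A(x_i)|^{-1/2}\prod_{j=1}^{d-1}(x_j-x_{j-1})^{-3/4}dx_0\cdots dx_{d-1}.
\]
We have $(x_j-x_{j-1})^{-3/4}\le(x_j-a_j)^{-3/8}(a_j-x_{j-1})^{-3/8}$. The integral converges because $1/2+3/8<1$.
\end{proof}

A spectral point is \emph{regular} if at most $s$ of its bands fail to be good.

\begin{corollary}\label{irregular}
The number of spectral points that are not regular is $O(h^{-d}\rho^{s/8})$.
\end{corollary}

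\begin{proof}
If $B_i$ is not good, then either one of $\gamma_i,\gamma_{i+1}$ is within $\rho$ of one of $a_i,a_{i+1}$, or $|\gamma_i-\gamma_{i+1}|<\rho$. This condition involves only $\gamma_i$ and $\gamma_{i+1}$, and defines a set of measure $O(\rho)$. Among more than $s$ such indices $i$ we can choose at least $s/2$, no two of them consecutive. The corresponding conditions involve disjoint sets of variables. Since $\eta\le\rho$, we get $|\mathcal S^+|\lesssim\rho^{s/2}$, and Proposition \ref{count} applies.
\end{proof}

\section{Estimates of periods}\label{sec4}

For a spectral point $V$ and a polynomial $P$ write
\[
|P|_V=\max\{|\Theta_i(P,V)|:B_i\text{ is good}\}.
\]
By \eqref{contour}, $|P|_V\lesssim\rho^{-C}\|P\|$. All polynomials $P$ in this section are real and have degree at most $d+4$.

We say that two spectral points $V,\widetilde V$ with the same $\ba$ are \emph{transversal} if both are regular and
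\begin{equation}\label{trans}
|P_{\beta,\kappa}|_V+|P_{\beta,\tilde\kappa}|_{\widetilde V}\ge\varepsilon\,|(\beta,\kappa,\tilde\kappa)|\qquad\text{for all }\beta,\kappa,\tilde\kappa .
\end{equation}
Our aim is to show that very few pairs fail to be transversal. The first lemma says that few polynomials have small periods at a given spectral point. The second says that a given polynomial has small periods at few spectral points.

\begin{lemma}\label{kernel}
Let $V$ be regular. The space $\mathcal K_V=\{P:|P|_V=0\}$ has dimension at most $s+6$, and $\dist(P,\mathcal K_V)\lesssim\rho^{-C}|P|_V$.
\end{lemma}

\begin{proof}
Let $n\ge d-1-s$ be the number of good bands. For each of them, the mean value theorem gives $\Theta_i(P,V)=P(t_i)\Theta_i(1,V)$ with $t_i\in B_i$. Here $\Theta_i(1,V)\gtrsim1$. Points $t_i$ in consecutive good bands are at least $\rho$ apart, and all other mutual distances are $\gtrsim1$. If $\deg P<n$, Lagrange interpolation gives $\|P\|\lesssim\rho^{-2}|P|_V$. So the map sending $P$ to its $n$ good periods has a tame right inverse. Its kernel has dimension $d+5-n\le s+6$.
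\end{proof}

\begin{lemma}\label{nonconc}
Let $\|P\|\asymp1$. The number of regular spectral points $V$ with $|P|_V\le\varepsilon^{1/2}$ is $O(h^{-d}\varepsilon^{r/8}\rho^{-Cd})$.
\end{lemma}

\begin{proof}
There are $O(1)$ possibilities for the set of indices of good bands, so we may fix this set. Let $\mathcal S\subset\mathcal Z$ be the set of spectral points in question.

Let $3\ell$ be the least length of $I_1,\dots,I_{d-1}$. Let $P_i$ be the monic real polynomial whose zeros are the complex zeros of $P$ within distance $\ell$ of $I_i$. Then $|P/P_i|\asymp1$ on $I_i$. Each zero of $P$ is used for at most two indices, so at most $(d+4)/5$ of the $P_i$ have degree at least $10$. Consequently we can choose:
\begin{itemize}
\item a set $\mathcal I$ of $r$ indices $i\le d/2$, no two consecutive, with $B_i$ good and $\deg P_i\le9$;
\item a set $\mathcal M$ of $10r$ indices $m\in[d/2+3,d-1]$, any two differing by at least $3$.
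\end{itemize}
The roots $\gamma_m$, $m\in\mathcal M$, are at distance $\gtrsim1$ from one another and from the intervals $I_i$, $i\in\mathcal I$.

Consider the map $G(z)=(\Theta_i(P,V_z))_{i\in\mathcal I}$ near a point of $\mathcal S$. By \eqref{contour}, it extends to a tame holomorphic map on a ball of radius $\rho^C$ about that point. We claim that its differential at the point has a tame right inverse.

Let $U$ be a real polynomial of degree less than $10r$, and write
\[
\frac{U(t)}{D(t)}=\sum_{m\in\mathcal M}\frac{v_m}{t-\gamma_m},\qquad D(t)=\prod_{m\in\mathcal M}(t-\gamma_m).
\]
Then $|v|\lesssim\|U\|$. Moving the roots $\gamma_m$ with velocities $v_m$ does not move the bands $B_i$, $i\in\mathcal I$, and gives
\begin{equation}\label{dG}
\partial_vG_i=\frac12\int_{B_i}\frac{PU}{D\,\Pi\sqrt{AV}}\,dt .
\end{equation}
Given a unit vector $\xi\in\R^{\mathcal I}$, take $U=U_0\prod_{i\in\mathcal I}P_i$. Here $U_0$ is, up to sign, a product of at most $r-1$ factors $t-u$, where each $u$ is the midpoint of an interval $I_{i+1}$ with $i\in\mathcal I$. Thus $\deg U<10r$ and $\|U\|\lesssim1$. On $I_i$, $i\in\mathcal I$, the function $PU/(D\Pi)$ equals $P_i^2$ times a function of constant sign and of size $\asymp1$. By the choice of $U_0$ we can make this sign agree with that of $\xi_i$, for all $i\in\mathcal I$ at once. Since $|B_i|\ge\rho$ and $P_i$ is monic of degree at most $9$, \eqref{dG} yields
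\[
\xi\cdot\partial_vG\gtrsim\sum_{i\in\mathcal I}|\xi_i|\int_{B_i}P_i^2\,dt\gtrsim\rho^{19}.
\]
The transpose of the differential is therefore bounded below by a multiple of $\rho^{19}$. This proves the claim.

Cover $\mathcal S^+$ by $O(\rho^{-C'd})$ balls of radius $\rho^{C'}$ centered at points of $\mathcal S$, where $C'$ is a sufficiently large absolute constant. In each ball, $G$ is injective with a tame Lipschitz inverse on every slice parallel to the $r$-dimensional range of the right inverse at the center. On the part of $\mathcal S^+$ in the ball we have $|G|\lesssim\varepsilon^{1/2}+\eta\rho^{-C}\lesssim\varepsilon^{1/2}$. By Fubini's theorem, $|\mathcal S^+|\lesssim\varepsilon^{r/2}\rho^{-Cd}$. Now apply Proposition \ref{count}.
\end{proof}

\begin{proposition}\label{pairs}
There is an absolute constant $c>0$ such that, for each $\ba\in\mathcal A$, the number of pairs of spectral points that are not transversal is $O(h^{-2d+cd})$.
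\end{proposition}

\begin{proof}
By Corollary \ref{irregular}, there are $O(h^{-2d}\rho^{s/8})$ pairs in which one point is not regular. For any other non-transversal pair, \eqref{trans} fails at some unit vector $(\beta,\kappa,\tilde\kappa)$. By symmetry we may assume $|\kappa|\ge|\tilde\kappa|$. Then $\|P_{\beta,\kappa}\|\asymp1$ by \eqref{Pnorm}.

Fix $\widetilde V$. By Lemma \ref{kernel}, $P_{\beta,\tilde\kappa}$ is within $O(\varepsilon\rho^{-C})$ of $\mathcal K_{\widetilde V}$. Also $P_{\beta,\kappa}-P_{\beta,\tilde\kappa}=P_{0,\kappa-\tilde\kappa}$ lies in a fixed space of dimension at most $2$. So $P_{\beta,\kappa}$ is within $O(\varepsilon\rho^{-C})$ of one of $O(\varepsilon^{-s-8})$ polynomials $P$ of norm $\asymp1$, which depend only on $\ba$ and $\widetilde V$. For this $P$ and small $h$ we have $|P|_V\le\varepsilon^{1/2}$. Lemma \ref{nonconc} bounds the number of possible $V$.

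Summing over $\widetilde V$, we find that the total number of pairs is
\[
\lesssim h^{-2d}\big(\rho^{s/8}+\varepsilon^{r/8-s-8}\rho^{-Cd}\big).
\]
For $d\ge10^5$ we have $r/8-s-8\ge d/1000$ and $s\ge d/(2\cdot10^4)$. Moreover $\rho^{-Cd}\le\varepsilon^{-d/10^4}$ by the choice of $\delta$. The proposition follows.
\end{proof}

\section{Exponential sums and Weyl's law}\label{sec5}

\subsection{A mean square estimate}

Fix $\chi\in C_c^\infty((1/4,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[1/2,3]$. Put
\[
S_h(\tau,\ba)=\sum_j\chi(h\mu_j)e^{-\mathrm i\tau\mu_j}.
\]
This sum has $O(h^{-d})$ terms.

\begin{theorem}\label{meansquare}
Let $\psi\ge0$ be smooth and supported in the interior of $\mathcal A$, and let $\tau_0>0$. With $c$ as in Proposition \ref{pairs}, and uniformly for $|\tau|\ge\tau_0$,
\[
\int|S_h(\tau,\ba)|^2\psi(\ba)\,d\ba\lesssim_{\psi,\tau_0}h^{-2d+cd}.
\]
\end{theorem}

\begin{proof}
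We work in the space of triples $z=(\ba,V,\widetilde V)$, and put $\phi=E^{1/2}-\widetilde E^{1/2}$. For a pair of labels let
\[
\Sigma=\{z:(\ba,V)\in\Sigma_\iota,\ (\ba,\widetilde V)\in\Sigma_{\tilde\iota}\}.
\]
By Lemma \ref{branch}, $\Sigma$ is a closed submanifold and a graph over the variable $\ba$. The part of it formed by spectral points has volume $O(h^{-C_d})$. The integral to be estimated is the sum, over $O(h^{-2d})$ pairs of labels, of
\[
\int_\Sigma e^{-\mathrm i\tau\phi/h}\,\chi(E^{1/2})\chi(\widetilde E^{1/2})\psi(\ba)\,d\ba .
\]
Insert a nonnegative partition of unity in $z$, whose members have supports of diameter at most $\varepsilon^2$ and derivatives of order $m$ of size $O(\varepsilon^{-2m})$. We obtain $O(h^{-C_d})$ terms
\begin{equation}\label{piece}
\int_\Sigma e^{-\mathrm i\tau\phi/h}\Omega,
\end{equation}
where $\Omega$ is a smooth compactly supported function of $z$ times the differential form $d\ba$.

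Consider first the terms for which $\Sigma\cap\operatorname{supp}\Omega$ contains no transversal pair. Taking absolute values and using Proposition \ref{pairs}, we see that together they contribute $O(h^{-2d+cd})$. It suffices to show that each remaining term is $O(h^N)$ for every $N$.

Let $z_*\in\Sigma\cap\operatorname{supp}\Omega$ be a transversal pair. Apply Proposition \ref{deform} to both of its spectral points, marking the functions attached to the second by tildes. Consider the linear map
\[
\mathcal T(z):(\theta,\tilde\theta)\longmapsto\Big(\sum_i\theta_i\dot\ba^i-\sum_i\tilde\theta_i\dot{\tilde\ba}^i,\ \sum_i\theta_ik^i,\ -\sum_i\tilde\theta_i\tilde k^i\Big).
\]
By Proposition \ref{deform}(3) and \eqref{trans}, the transpose of $\mathcal T(z_*)$ is bounded below by a multiple of $\varepsilon$. So $\mathcal T(z_*)$ has a right inverse $R$ of norm $O(\varepsilon^{-1})$. Since $\mathcal T$ is tame and holomorphic, $R(\mathcal T(z)R)^{-1}$ is a holomorphic right inverse of $\mathcal T(z)$, of norm $O(\varepsilon^{-1})$, on the complex ball $|z-z_*|\le\varepsilon^{3/2}$. We use it to solve
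\[
\mathcal T(z)(\theta,\tilde\theta)=(\ba,0,0).
\]

We also need the scaling direction. Lemma \ref{variation} with $X=x$ shows that the vector $(\ba,(d-2)\widetilde V-x\widetilde V')$ is tangent to $\Sigma_{\tilde\iota}$. The derivative of $\widetilde E$ along it is $-\widetilde E$. Define the vector field
\[
\mathcal X=\frac2{\widetilde E^{1/2}}\Big(\sum_i\theta_i\dot\ba^i,\ \sum_i\theta_i\dot V^i,\ \sum_i\tilde\theta_i\dot{\widetilde V}{}^i+(d-2)\widetilde V-x\widetilde V'\Big).
\]
It is real at real points and has the following three properties.
\begin{enumerate}
\item $\mathcal X\phi=1$. Indeed, Proposition \ref{deform}(1) gives $\mathcal XE=0$ and $\mathcal X\widetilde E=-2\widetilde E^{1/2}$.
\item On $\operatorname{supp}\Omega$ its derivatives of order $m\ge0$ are $O(\varepsilon^{-2-2m})$, by Cauchy's estimates.
\item On $\Sigma\cap\operatorname{supp}\Omega$ it lies within $O(h^{M-2d-1})$ of the tangent space of $\Sigma$. Indeed, $\sum_i\theta_i\dot\ba^i=\sum_i\tilde\theta_i\dot{\tilde\ba}^i+\ba$. So Proposition \ref{deform}(2) shows that the derivatives along $\mathcal X$ of all $2d$ functions defining $\Sigma$ are $O(h^{M-1})$. Lemma \ref{branch} converts this into the stated bound.
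\end{enumerate}

Let $\mathcal L$ be the Lie derivative along $\mathcal X$. Let $\Omega'$ be any smooth form of degree $\dim\Sigma$ supported in $\operatorname{supp}\Omega$. By Cartan's formula and Stokes' theorem, $\int_\Sigma\mathcal L\Omega'$ is the integral over $\Sigma$ of the contraction of $d\Omega'$ with $\mathcal X$. The tangential part of $\mathcal X$ contributes nothing to this integral. Hence (3) gives
\[
\int_\Sigma\mathcal L\Omega'=O\big(h^{M-C_d}\sup|d\Omega'|\big).
\]
We apply this to $\Omega'=e^{-\mathrm i\tau\phi/h}\mathcal L^j\Omega$. Using (1), we get
\[
\int_\Sigma e^{-\mathrm i\tau\phi/h}\mathcal L^j\Omega=\frac h{\mathrm i\tau}\int_\Sigma e^{-\mathrm i\tau\phi/h}\mathcal L^{j+1}\Omega+O\big(h^{M-C_d}\|\mathcal L^j\Omega\|_{C^1}\big).
\]
By (2), $\|\mathcal L^j\Omega\|_{C^1}\lesssim\varepsilon^{-4j-2}$. Since $h\varepsilon^{-4}=h^{3/5}$, after $m$ steps we find that \eqref{piece} is $O(h^{-C_d}(h^{3m/5}+h^M))$. Here $C_d$ does not depend on $m$ or $M$, both of which are arbitrary. This completes the proof.
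\end{proof}

\subsection{Weyl's law}

We use Ivrii's description \cite{Iv} of the singularity of the wave trace at time zero. It requires no assumption on periodic trajectories, and can be stated as follows.

\emph{For a bounded smooth domain with the Dirichlet or Neumann condition there is $\tau_1>0$ with this property. If $\widehat\varphi\in C_c^\infty((-\tau_1,\tau_1))$ equals $1$ near $0$, then $\sum_j\varphi(\mu-\mu_j)$ has a complete asymptotic expansion in the powers $\mu^{d-1},\mu^{d-2},\dots$ as $\mu\to+\infty$.}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $C_0\ge10^5$ so that $d\ge C_0K$ implies $cd/2\ge K+1$. Let $h$ run through the numbers $2^{-m}$, $m\in\mathbb N$, and put $T=h^{-K}$. By Theorem \ref{meansquare} and the Cauchy--Schwarz inequality,
\[
\int\sum_hh^{d-K}\int_{\tau_0\le|\tau|\le T}|S_h(\tau,\ba)|\frac{d\tau}{|\tau|}\,\psi(\ba)\,d\ba\lesssim\sum_hh\log(1/h)<\infty .
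\]
We use countably many choices of $\mathcal A$, $\psi$ and $\tau_0$. It follows that for almost every $\ba$, and every $\tau_0>0$,
\begin{equation}\label{ae}
\int_{\tau_0\le|\tau|\le T}|S_h(\tau,\ba)|\frac{d\tau}{|\tau|}=O(h^{K-d}).
\end{equation}
Fix such an $\ba$ and write $\mathscr N=\mathscr N_{\mathscr D}$. From now on the implied constants may depend on $\ba$.

Take $\varphi$ as in Ivrii's theorem, with $\widehat\varphi=1$ on $[-\tau_0,\tau_0]$. Since $K<d$, integration gives
\[
\mathscr N*\varphi(\mu)=W(\mu)+O(\mu^{d-K}),\qquad W(\mu)=\sum_{j<K}c_j'\mu^{d-j},
\]
for some constants $c_j'$. Let $w\ge0$ be a Schwartz function with integral $1$ and with $\widehat w$ supported in $[-1,1]$. Put $w_T(\mu)=Tw(T\mu)$. Then
\[
\mathscr N*w_T(\mu)-\mathscr N*\varphi*w_T(\mu)=\sum_j\Psi(\mu-\mu_j),\qquad
\widehat\Psi(\tau)=\frac{(1-\widehat\varphi(\tau))\,\widehat w(\tau/T)}{\mathrm i\tau}.
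\]
The function $\Psi=(\mathbf 1_{[0,\infty)}-\mathbf 1_{[0,\infty)}*\varphi)*w_T$ is bounded and rapidly decreasing, uniformly in $T\ge1$. So for $3/4\le h\mu\le5/2$ we may insert the factor $\chi(h\mu_j)$ into the sum, with an error smaller than any power of $h$. The sum becomes
\[
\frac1{2\pi}\int\widehat\Psi(\tau)e^{\mathrm i\tau\mu}S_h(\tau,\ba)\,d\tau ,
\]
which is $O(h^{K-d})$ by \eqref{ae}. Also $\mathscr N*\varphi*w_T(\mu)=W(\mu)+O(\mu^{d-K})$. Therefore
\[
\mathscr N*w_T(\mu)=W(\mu)+O(\mu^{d-K}),\qquad3/4\le h\mu\le5/2 .
\]

Now let $1\le h\mu\le2$ and $u=1/(hT)=h^{K-1}$. The function $\mathscr N$ is nondecreasing and of polynomial growth, and $w\ge0$ is rapidly decreasing. Hence
\[
\mathscr N*w_T(\mu-u)-O(1)\le\mathscr N(\mu)\le\mathscr N*w_T(\mu+u)+O(1).
\]
Since $W(\mu\pm u)=W(\mu)+O(\mu^{d-K})$, we obtain $\mathscr N(\mu)=W(\mu)+O(\mu^{d-K})$ for all large $\mu$. Inserting this in $\int e^{-t\mu^2}d\mathscr N(\mu)$ and comparing with \eqref{heat} gives $c_j'=c_j$.
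\end{proof}

\begin{remark}
We do not know whether the expansion holds for every ellipsoid with distinct semi-axes. The contribution of a nondegenerate torus of periodic orbits suggests that the optimal error for a typical ellipsoid is of order about $\mu^{(d-1)/2}$. This too remains open.
\end{remark}

\end{document}
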